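\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\medskip\noindent\textsc{#1.}\ }

\title{\bf Embedding tree metrics in fixed dimension\\ with distortion polynomial in the optimum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\ge2$, and let $c_d(X)$ be the least distortion of an embedding of a finite tree metric $X$ into $\R^d$. We prove that $c_d(X)$ is polynomially equivalent to the least $Q$ such that every ball of radius $R$ contains at most $Q(R/r)^{d-1/Q}$ points at mutual distance at least $r$, for all $r\le R$. The bounds involve neither the number of points nor the range of the distances. The proof gives a polynomial-time algorithm that embeds any tree metric into $\R^d$ with distortion polynomial in the optimum. Such algorithms were known for trees when $d=1$ and for ultrametrics when $d\ge2$; for general metrics and $d\geq3$ none exists unless $\mathrm P=\mathrm{NP}$. As an application, a uniform random tree on $n$ vertices embeds in the plane with distortion polylogarithmic in $n$.
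\end{abstract}

\section{Introduction}

Low-distortion embeddings became a standard algorithmic tool with the work of Linial, London and Rabinovich \cite{LLR}. If the dimension of the Euclidean target is unrestricted, an optimal embedding can be found by semidefinite programming. If the dimension $d$ is fixed, as it is when the data are to be drawn, the problem is much harder. Even a star on $n$ points requires distortion of order $n^{1/d}$. For trees, Gupta \cite{Gu00} proved the upper bound $O(n^{1/(d-1)})$, and Babilon, Matou\v sek, Maxov\'a and Valtr \cite{BMMV} obtained the optimal bound $O(\sqrt n)$ for unweighted trees in the plane. These worst-case bounds say nothing about an input that happens to embed well. One therefore looks for algorithms whose distortion is controlled by the optimal distortion $c$ of the given input.

Matou\v sek and Sidiropoulos \cite{MS} showed that for $d\ge3$ it is NP-hard to distinguish metrics with $c=O(1)$ from metrics for which $c$ is a power of $n$. So a guarantee polynomial in $c$ can only be expected for special classes. On the line, such guarantees hold for unweighted graphs \cite{BDG} and for weighted trees \cite{BCIS05}. For $d\ge2$, B\u adoiu, Chuzhoy, Indyk and Sidiropoulos \cite{BCIS06} achieved distortion $c^{O(d)}$ for ultrametrics. For the same class, de Berg, Onak and Sidiropoulos \cite{BOS} obtained an approximation ratio polylogarithmic in the spread. Trees are the first class beyond ultrametrics, and to our knowledge the following two questions have remained open in every dimension $d\ge2$:
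\begin{itemize}
\item[(i)] \emph{Which tree metrics embed into $\R^d$ with small distortion?}
\item[(ii)] \emph{Can one efficiently find an embedding with distortion polynomial in the optimum?}
\end{itemize}
A large random tree has about $(R/r)^2$ points at mutual distance $r$ in a ball of radius $R$, just like the plane. Volume alone does not decide whether it fits there, which suggests a third question:
\begin{itemize}
\item[(iii)] \emph{How much distortion is needed to draw a typical tree in the plane?}
\end{itemize}

We answer all three, with (i) and (iii) answered up to a bounded power. The closest structural results are the following. Gupta, Krauthgamer and Lee \cite{GKL} embed doubling trees with bounded distortion in a dimension that depends on the doubling constant; see also \cite{LNP,DEV}. There the dimension cannot be prescribed. For quasi-arcs the optimal dimension is governed by the Assouad dimension \cite{HM,DV}, and Kinneberg \cite{Kin} asked about the analogous statement for quasi-trees in the plane. Planar quasisymmetric embeddings of trees with uniformly separated branch points are constructed in \cite{CGIV}. We consider only subsets of geodesic trees. On the other hand, we assume no separation of branch points, and the main point for us is that all bounds are polynomial.

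\medskip\noindent\textbf{Organization of the paper.} Section~\ref{sec:set} fixes the terminology. Section~\ref{sec:res} states the results and explains the method. The embedding is built in Section~\ref{sec:emb}. The matching lower bound and the algorithm are in Section~\ref{sec:char}, and the applications are in Section~\ref{sec:app}. A technical reduction is proved in the appendix.

\section{Settings and preliminaries}\label{sec:set}

The dimension $d\ge2$ is fixed. The letter $C$ denotes constants that depend only on $d$ and may change from one occurrence to the next.

\subsection{Distortion and packing}

A \emph{tree metric} is a set $X$ of $n\ge2$ points of a finite tree with positive edge lengths, equipped with the path distance, which we write $|xy|$. Weighted trees and finite ultrametrics are examples. The \emph{spread} $\Phi(X)$ is the ratio of the largest to the smallest nonzero distance. The \emph{distortion} of an injective map $f:X\to\R^d$ is the product of the Lipschitz constants of $f$ and $f^{-1}$. The least possible distortion is denoted $c_d(X)$.

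A set is \emph{$r$-separated} if its distinct points are at distance at least $r$. Balls are closed. For $Q\ge2$, a metric space satisfies the packing condition $(\mathrm P_Q)$ if
\[
\#S\le Q\,(R/r)^{d-1/Q}
\]
whenever $0<r\le R$ and $S$ is an $r$-separated subset of a ball of radius $R$. The condition becomes weaker as $Q$ grows. Let $Q_d(X)$ be the least $Q\ge2$ for which $X$ satisfies it; clearly $Q_d(X)\le n$. The \emph{volume ratio} $\Delta_d(X)$ is the supremum of $(r/R)^d\,\#S$ over the same $r$, $R$ and $S$.

\subsection{Geodesic trees, branches and hairs}

A \emph{geodesic tree} $T$ is a finite weighted tree whose edges are regarded as intervals. Its root $o$ will always have degree one. The \emph{depth} of $x$ is $t(x)=|ox|$, and $T_x$ is the subtree formed by $x$ and its descendants. The \emph{reach} of $x$ is the largest depth in $T_x$, and its \emph{height} $h(x)$ is its reach minus its depth. Two points are \emph{incomparable} if neither descends from the other. A \emph{junction} is a point of degree at least three. Descending paths are parametrized by depth, which we also call \emph{time}. We order the children at each junction. This induces a \emph{planar order} on every set of pairwise incomparable points.

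\head{Branches} Join $o$ to a deepest leaf, remove this path, and repeat in each remaining component. This splits $T$ into descending paths called \emph{branches}. Each runs from its \emph{base} to a leaf, and the base is a junction except for the first branch. If a point lies on a branch and is not its base, then its reach is the depth of the leaf of that branch. We call this depth the reach of the branch.

\head{Hairs} Each branch other than the first defines a \emph{hair}, which consists of the branch and all descendants of its points other than the base. The base is called the \emph{foot} of the hair. The height of the hair is the length of the branch. If $q$ is neither a junction nor a leaf, we also allow $T_q$ as a hair with foot $q$, when we say so explicitly.

\section{Main results}\label{sec:res}

\subsection{Characterization and algorithm}

\begin{thm}\label{thm:char}
For every tree metric $X$,
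\begin{compactenum}[i)]
\item $c_d(X)\le Q_d(X)^{C}$;
\item $Q_d(X)\le C\,c_d(X)^{3d}$.
\end{compactenum}
\end{thm}

\begin{thm}\label{thm:alg}
There is a deterministic algorithm which, given a tree metric $X$, computes an embedding into $\R^d$ of distortion at most $(2c_d(X))^{C}$. Its running time is polynomial in $n$ and $\log\Phi(X)$.
\end{thm}

The input is a weighted tree with $O(n)$ vertices and the points of $X$ marked. Running time is counted in the usual real-RAM model, with square roots and $d$-th roots. Our exponents are large and we have not optimized them. In particular, we do not obtain a constant or polylogarithmic approximation \emph{ratio}.

Both hypotheses of Theorem~\ref{thm:char} matter. For $d=1$, a tripod with three long legs has $Q_1=O(\log n)$ but needs distortion of order $n$. The Laakso graphs are series-parallel and have bounded $Q_2$, yet their distortion is unbounded even in Hilbert space \cite{LP}.

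\subsection{Two applications}

Up to a logarithm, volume is the only obstruction to embedding a tree.

\begin{cor}\label{cor:vol}
For every tree metric $X$,
\[
\tfrac13\,\Delta_d(X)^{1/d}\le c_d(X)\le\big(e\,\Delta_d(X)+\ln\Phi(X)\big)^C .
\]
\end{cor}

\begin{cor}\label{cor:rand}
Let $\mathcal T_n$ be a critical Galton--Watson tree conditioned to have $n$ vertices, whose offspring law has positive variance and some finite exponential moment. With probability tending to one, $c_d(\mathcal T_n)\le(\log n)^C$. For the uniform labelled tree we also have $c_d(\mathcal T_n)\ge(\log n)^{1/d-o(1)}$ with probability tending to one.
\end{cor}

On the line, the volume bound already forces distortion of order at least $\sqrt n$ for these trees. So the distortion drops from polynomial to polylogarithmic exactly at $d=2$.

\subsection{Overview of the main techniques}

The core of the paper is the following statement.

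\begin{prop}\label{prop:main}
Let $T$ be a geodesic tree satisfying $(\mathrm P_Q)$, whose root is at distance at least $h(o)/2$ from every junction. Then $T$ embeds into $\R^d$ with distortion at most $Q^C$.
\end{prop}

There are three difficulties. First, the packing exponent is only $1/Q$ below $d$, so we can waste only a fraction of about $1/Q$ of the volume at each scale. Second, the bases of long branches may be arbitrarily close together, and in the plane these branches cannot cross. Third, the stretching of paths and the flattening of regions must not accumulate over the scales.

We decompose $T$ recursively into three kinds of tiles. A \emph{crown} is a full subtree. It is drawn in a cube whose volume is given by a recursive equation, and its subcrowns are packed in that cube with almost no waste. A \emph{fork} is a cluster of junctions. A \emph{link} is a segment together with its hairs. Forks and links use space wastefully, but inside a crown they are confined to a thin margin. The central segment of a link is drawn once as a straight line and never modified, so that stretching does not accumulate.

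Several ingredients have precedents. Decompositions into descending paths are standard for embedding trees \cite{Mat,GKL,LNP}. Assigning inflated volumes to subtrees, and cutting a box across its longest side, come from the work on ultrametrics \cite{BCIS06,BOS}. We choose cutting points by the nested-interval method used to construct badly approximable numbers \cite{Sch}. The lower bound is a quantitative form of the fact that porous sets have Assouad dimension less than $d$ \cite{Luu}. The passage to geodesic trees uses the theorem of Gupta \cite{Gu01} and a device of Gupta and Talwar \cite{GT}.

\section{Construction of the embedding}\label{sec:emb}

In this section $T$ is as in Proposition~\ref{prop:main}. Let $N=\lceil C_0Q\rceil$, where $C_0$ depends only on $d$ and is large enough for $N$ to exceed all the constants that appear below. Put
\[
\theta=N^{-6},\quad M=N^{19},\quad B=N^{25},\quad V=2N^7,\quad W=N^8,\quad \eta=N^{-10},\quad \omega=N^{-60d}.
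\]
We write $a\lesssim b$ for $a\le N^Cb$, and $a\approx b$ if both $a\lesssim b$ and $b\lesssim a$. No implied exponent depends on the depth of the recursion.

\subsection{Clean points}

\begin{lem}\label{lem:count}
A ball of radius $50r$ contains at most $N$ pairwise incomparable points of height at least $r$. It contains the bases of at most $N$ branches of length at least $r$.
\end{lem}
\begin{proof}
Move a distance $r$ deeper from each of the points, or along each of the branches. The resulting points are $r$-separated and lie in a ball of radius $51r$.
\end{proof}

A point $z$ is \emph{$\rho$-clean} if $|zy|\ge\theta\min(\ell,\rho)$ whenever a junction $y$ is the base of a branch of length $\ell$. A $\rho$-clean point is not a junction, and it is $\rho'$-clean for all $\rho'\le\rho$.

\begin{lem}\label{lem:clean}
Let $\gamma_1,\dots,\gamma_m$ be descending paths, with $m\le N$.
\begin{compactenum}[i)]
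\item If they are defined on a time interval $I$ of length $\rho$, there is $a\in I$ such that all $\gamma_i(a)$ are $\rho$-clean.
\item Suppose that all $\gamma_i(a)$ are $\rho$-clean and that the paths are defined up to time $a+\theta\rho/2$. Then there is $b\in[a+\theta\rho/4,\,a+\theta\rho/2]$ such that all $\gamma_i(b)$ are $\theta\rho/4$-clean. No branch of length at least $\rho$ has its base on any $\gamma_i([a,b])$.
\end{compactenum}
\end{lem}
\begin{proof}
\emph{i)} Let $\lambda_j=\rho N^{-3j}$. We choose nested intervals $I_j$ of length $\lambda_j$, starting with $I_0=I$. By Lemma~\ref{lem:count}, at most $N^2$ branches of length at least $\lambda_j$ have their base within distance $\lambda_j$ of some $\gamma_i(I_j)$. Divide $I_j$ into $N^3$ equal intervals. One of them is at distance at least $\lambda_{j+1}$ from the depths of all these bases, and we call it $I_{j+1}$.

Let $a\in\bigcap_jI_j$. For a branch of length $\ell$, take the least $j\geq0$ with $\lambda_j\le\ell$. Then $\lambda_j\ge N^{-3}\min(\ell,\rho)$, and the base is at distance at least $\lambda_{j+1}\ge\theta\min(\ell,\rho)$ from every $\gamma_i(a)$.

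\emph{ii)} The first claim follows from \emph{i)}, and the second from the definition of clean points.
\end{proof}

\subsection{The recursive decomposition}\label{sec:dec}

A \emph{tile} is a subtree with distinguished points called \emph{ports}. It is of one of three kinds.
\begin{itemize}
\item A \emph{link of scale $r$} has two $\omega r$-clean ports $p$ and $q$ on the same branch, with $q$ deeper and $\omega r\le|pq|\le r$. It consists of $[p,q]$ and the hairs with foot on $[p,q]$. These hairs must have height at most $r$.
\item A \emph{fork of scale $r$} is given by a point $p$, its \emph{entry}, and two times $t_1$ and $\tau$. Writing $t_0=t(p)$, we require
\[
t_0+r/4\le t_1\le t_0+r,\qquad t_0+2r\le\tau\le t_0+Mr,\qquad h(p)\ge2r .
\]
The \emph{exits} are the points of $T_p$ of depth $t_1$ and reach at least $\tau$; there may be none. The tile is $T_p$ without the strict descendants of the exits. Its ports are the entry and the exits, and they must be $\theta^2r$-clean.
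\item A \emph{crown} is a subtree $T_p$ whose only port $p$ is $\omega h(p)$-clean.
\end{itemize}
The whole tree is a crown. A link or fork of scale $r$ has diameter $\approx r$. Two exits of a fork are at distance at least $\theta^3r$, because the path between them contains the base of a branch of length at least $r$. Hence distinct ports of a tile $P$ are always at distance $\approx\diam P$.

We now divide each tile into smaller tiles, called its \emph{pieces}, and possibly a segment, called its \emph{spine}. All choices are made by some fixed rule.

\head{Cutting a hair into levels} Consider a hair of height $h$, and measure depth and reach from its foot. For $k\in\mathbb Z$ let $r_k=2^k$. At most $N$ points of the hair have depth $r_k$ and reach at least $Mr_k$. Apply Lemma~\ref{lem:clean} with $\rho=r_k/8$ to the paths leading to them. This gives times $a_k\in[3r_k/4,\,7r_k/8]$ and $b_k\in(a_k,r_k]$. Between these two times each path stays on one branch and carries only hairs of height less than $r_k/8$.

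The \emph{pieces of level $k$} are the following tiles of scale $r_k$:
\begin{compactitem}
\item for each point of depth $a_{k-1}$ and reach at least $Mr_{k-1}$, the link that follows its branch up to time $b_{k-1}$;
\item for the endpoint of each such link, the fork with this entry, with $t_1=a_k$ and $\tau=Mr_k$.
\end{compactitem}
The exits of the forks of level $k$ are exactly the starting points of the links of level $k+1$. The pieces cover the hair except for its foot. If level $k$ is not empty, then
\begin{equation}\label{eq:level}
r_k\le 2h/M,\quad\text{and every point of level $k$ is at distance at least $3r_k/8$ from the foot.}
\end{equation}

\head{Dividing a link} The spine is $[p,q]$. The pieces are those of all its hairs, at all levels.

\head{Dividing a fork} There is no spine. Put $\tau'=t_0+2r$ and $r'=2r/M$. The \emph{strands} are the paths from $p$ to the points of depth $t_1$ and reach at least $\tau'$. There is at least one strand, and there are at most $N$. A time is \emph{critical} if two strands separate at that time. There are fewer than $N$ critical times. Strands separate at the base of a branch of length at least $r$, so all critical times are at least $t_0+\theta^3r$.

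Let $s_i=t_0+ir'/2$, and let $i^*$ be the largest $i$ with $s_i+r'\le t_1-\theta^3r/2$. For $1\le i\le i^*$, apply Lemma~\ref{lem:clean} to the strands with $\rho=r'/8$. This gives times $a_i\in[s_i,s_i+r'/8]$ and $b_i$ such that $[a_i,b_i]$ contains no critical time. Since $r'$ is much smaller than $\theta^3r$, no critical time precedes $b_1$, and $a_{i^*}>t_1-\theta^3r$. The \emph{windows} $[b_i,a_{i+1}]$, for $1\le i<i^*$, have lengths in $[r'/4,r']$. Select the last window and all windows that contain a critical time. At most $N$ windows are selected. The pieces are arranged in successive \emph{rows}.
\begin{compactitem}
\item In a selected window $[b_i,a_{i+1}]$, each point of a strand at time $b_i$ is the entry of a fork of scale $r'$, with exit time $a_{i+1}$ and threshold $\tau'$. Note that $Mr'=2r$.
\item Before the first selected window, and between consecutive selected windows, the strands do not separate. Each one stays on a branch and carries hairs of reach less than $\tau'$. These portions are links of scale $2r$.
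\item The last row starts from the points $z$ of the strands at time $a_{i^*}$. If $z$ has reach at least $\tau$, its branch leads to an exit. That exit is $\theta^2r$-clean, so no branch of length at least $r$ is based in between. We get a link of scale $2r$, and every exit is reached in this way. If $z$ has reach less than $\tau$, we call $T_z$ a \emph{dead end}. We divide it into a link of scale $2r$ ending at time $b_{i^*}$, and a crown of height between $r$ and $Mr$.
\end{compactitem}
All new ports are $\theta r'/32$-clean and all these links have length at least $\theta r'/32$. This is more than the definitions of the tiles require.

\head{Dividing a crown} Let $\ell=h(p)$. Lemma~\ref{lem:clean} \emph{ii)}, applied along the branch of $p$ with $\rho=\omega\ell$, gives a \emph{first link} from $p$ to a point $p'$, of scale $\omega\ell$. Choose a point $q$ on the same branch which is not a junction and satisfies $\ell/(8V)\le|pq|\le\ell/(4V)$. The spine is $[p',q]$. We cut its hairs into levels, counting $T_q$ as one more hair.

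Let $k^*$ be the largest integer with $VMr_{k^*}\le\eta\ell/10$, so that $r_{k^*}\ge N^{-37}\ell$. We keep only the pieces of level at most $k^*$. At each exit $z$ of a fork of level $k^*$, apply Lemma~\ref{lem:clean} \emph{ii)} along the branch of $z$, with
\[
\rho=\sigma:=N^{-38d-29}\,\ell\le r_{k^*}/8 .
\]
This gives a \emph{top link} of scale $\sigma$ from $z$ to a point $z'$. Since $\theta\sigma/4\ge\omega\ell$, the subtree $T_{z'}$ is a crown. We call it a \emph{child} of $T_p$. Its height is at least $N^{-37}\ell$. The pieces of $T_p$ are the first link, the pieces of level at most $k^*$, the top links and the children.

\medskip
In all three cases, the pieces and the spine cover the tile and meet only at ports. A path can leave a piece only through one of its ports. The \emph{marks} of a tile are the points of its spine and the ports of its pieces. They include its own ports.

\begin{lem}\label{lem:shrink}
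Let $P_0\supset P_1\supset\cdots$ be tiles, each a piece of the preceding one. Then $\diam P_j\le\frac12\diam P_0$ for some $j\lesssim1$.
\end{lem}
\begin{proof}
Each $P_i$ contains a descending segment of length $\gtrsim\diam P_i$ whose interior avoids $P_{i+1}$. For a link or a crown, take the spine. For a fork, take the spine of one of its links other than $P_{i+1}$. These segments have disjoint interiors. Descending segments of length at least $a$ with disjoint interiors have $a/2$-separated midpoints. So $(\mathrm P_Q)$ bounds the number of $i$ with $\diam P_i>\frac12\diam P_0$.
\end{proof}

\subsection{The mass of a crown}

The relation ``child of'' defines a genealogy of crowns below any crown $T_p$. Write $g(z)$ for the generation of $T_z$ in it, with $g(p)=0$. Let $\lambda=(1-5\eta)^{-d}$, and define the \emph{mass}
\[
\mu(p)=\sup_{\mathcal A}\ \sum_{z\in\mathcal A}\lambda^{g(z)}h(z)^d .
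\]
Here $\mathcal A$ ranges over the finite sets of crowns of the genealogy in which no crown contains another. The mass satisfies
\begin{equation}\label{eq:mass}
\mu(p)=\max\Big\{h(p)^d,\ \lambda\sum_{T_z\text{ child of }T_p}\mu(z)\Big\}.
\end{equation}
The next lemma is where we use that the packing exponent is below $d$.

\begin{lem}\label{lem:mass}
Along any line of descent, the height is at least halved every $W$ generations. Moreover, $h(p)\le\mu(p)^{1/d}\le Nh(p)$.
\end{lem}
\begin{proof}
Let $\ell=h(p)$, and follow a line of descent from $T_p$ for as long as the heights are at least $\ell/2$. A step through the point $q$ of the current crown increases the depth by at least $\ell/(16V)$. So there are at most $16V$ such steps. Every other step enters a new branch of length at least $\ell/2$ whose base is within distance $\ell$ of $p$. By Lemma~\ref{lem:count} there are at most $N$ of those. Since $16V+N<W$, the first claim follows.

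The ports of the crowns in $\mathcal A$ are pairwise incomparable. Consider those with $2^{-j-1}\ell<h(z)\le2^{-j}\ell$. Moving a distance $2^{-j-1}\ell$ deeper from each and using $(\mathrm P_Q)$, we see that there are at most $Q\,2^{(j+1)(d-1/Q)}$ of them. They satisfy $g(z)\le W(j+1)$. Also $\lambda^W\le\exp(10d/N^2)\le2^{1/(2Q)}$. Therefore
\[
\mu(p)\le\sum_{j\ge0}Q\,2^{(j+1)(d-1/Q)}\,2^{(j+1)/(2Q)}\,2^{-jd}\ell^d\le3\cdot2^dQ^2\ell^d\le N^d\ell^d .\qedhere
\]
\end{proof}

\subsection{Placing the tiles}\label{sec:place}

A \emph{frame} is a diagonal matrix $G$ with positive entries and determinant one, whose entries have ratios at most $N^{38d}$. Each tile is given a frame, and we describe it in the coordinates $\xi$ for which the actual point is $G\xi$. A frame changes lengths by a factor $\approx1$, so estimates stated with $\lesssim$ hold in all frames at once. Pieces inherit the frame of their tile, except for the children of a crown.

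An \emph{upright plane} is an affine plane with an origin and two orthonormal axes $e$ and $u$. The coordinates of a point of $\R^d$ along $e$ and $u$ are its \emph{abscissa} and \emph{elevation}.

Let $\ba,\bb\in\R^d$, let $\Lambda=\|\bb-\ba\|$ and $v=(\bb-\ba)/\Lambda$, and let $0<\beta\le1$. The \emph{spindle} with tips $\ba,\bb$ and slope $\beta$ is the open double cone
\[
\big\{\xi:\ \dist(\xi,\ba+\R v)<\beta\min\big(\langle\xi-\ba,v\rangle,\langle\bb-\xi,v\rangle\big)\big\}.
\]
Its \emph{length} is $\Lambda$ and its \emph{width} is $\beta\Lambda$. It contains the open ball of radius $\beta D/\sqrt2$ around any point of its axis at distance $D$ from the nearer tip.

A \emph{placement} of a tile $P$ consists of a frame, an open \emph{region} $\Omega_P$, and positions for the ports, of the following form.
\begin{itemize}
\item For a link of scale $r$, the region is a spindle of width at least $Wr$ and length at most $r/\omega^2$. The ports are at the tips.
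\item For a fork of scale $r$, let $L=Br$, and take an upright plane with the entry at its origin. The region is the set of points with abscissa in $(-L/2,L/2)$, elevation in $(0,L)$, and distance less than $L/2$ from the plane. The exits lie in the plane at elevation $L$. An exit has abscissa $jL/(4N)$ if it descends from the $j$-th starting point of the last row, in planar order.
\item For a crown $T_p$, the region is an axis-parallel cube of volume $\mu(p)$. The port is at a vertex.
\end{itemize}
In each case $\diam\Omega_P\approx\diam P$. The bound $r/\omega^2$ on the length will be clear each time we place a link, and we do not mention it again.

\begin{lem}[Rows]\label{lem:row}
In an upright plane, let $\ba_1,\dots,\ba_m$ have a common elevation, and let $\bb_1,\dots,\bb_m$ have an elevation larger by $Y$. Assume that both sequences have increasing abscissae, and that the $\bb_i$ are $g$-separated, where $g\le Y$. Assume also that the abscissae of $\ba_i$ and $\bb_i$ differ by at most $\Gamma Y$, where $\Gamma\ge1$. Then the spindles with tips $\ba_i,\bb_i$ and slope $\beta=g/(32\Gamma^2Y)$ are pairwise disjoint. They lie strictly between the two elevations and within distance $g$ of their axes, and they have width at least $g/(32\Gamma^2)$.
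\end{lem}
\begin{proof}
The lengths are between $Y$ and $2\Gamma Y$, which gives the last two claims. Let $\xi$ lie in the $i$-th spindle, and let $\xi'=(1-s)\ba_i+s\bb_i$ be its projection on the axis. Then $\|\xi-\xi'\|<2\beta\Gamma Y\min(s,1-s)$, and $2\beta\Gamma\le1/16$. So $\xi$ lies above $\ba_i$ by $\tilde sY$, where $s/2\le\tilde s<1$. Its distance to the point of the axis at the same elevation is at most
\[
3\Gamma\|\xi-\xi'\|<12\beta\Gamma^2Y\tilde s<\tilde sg/2 .
\]
At that elevation the axes are $\tilde sg$-separated, so the spindles are disjoint.
\end{proof}

The next lemma places the hairs of a spine. Put $w_k=2NBr_k=VMr_k$.

\begin{lem}[Hairs]\label{lem:comb}
Map a descending segment to the axis $e$ of an upright plane by an increasing piecewise linear map with speed at least $V$ and $\lesssim1$. Consider distinct hairs with their feet on this segment, and call the image of a foot the \emph{anchor} of the hair. The pieces of these hairs can be placed in disjoint regions of positive elevation, which contain no position of a port, in such a way that:
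\begin{compactenum}[i)]
\item the region of a piece of level $k$ lies within distance $3w_k$ of the anchor, hence within distance $6Vh$ if the hair has height $h$;
\item on the set formed by the segment and all the ports, distances between positions are $\approx$ distances in $T$.
\end{compactenum}
\end{lem}
\begin{proof}
Order the forks of level $k$ by the depth of their foot, then by a fixed order of the hairs sharing a foot, and then by the planar order. Divide the axis into cells $[iw_k,(i+1)w_k)$. The feet with anchors in one cell lie in a segment of length at most $w_k/V=Mr_k$. The entries of the corresponding forks of level $k$ are pairwise incomparable and have height at least $Mr_k/4$. By Lemma~\ref{lem:count}, there are at most $N$ of them. Put the entry of the $j$-th one at abscissa $iw_k+(2j-1)Br_k$ and elevation $w_k$, and use the same axes for its region. These regions are disjoint.

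The links of level $k$ join the exits of level $k-1$ to the entries of level $k$, and they preserve the order. Both ends of a link lie over the same cell of level $k$, because the cells are nested. So Lemma~\ref{lem:row} applies with $Y\ge w_k/4$, $\Gamma=4$ and $g=2Br_k$. The widths are at least $Br_k/256\ge Wr_k$, as required. Claim \emph{i)} follows from the construction and \eqref{eq:level}.

For \emph{ii)}, let $z$ be a port of a fork of level $k$. It is within $\lesssim r_k$ of its foot, both in $T$ and in the image. It is also at distance $\gtrsim r_k$ from every other point of the set, in both senses. Indeed, in $T$ a path from $z$ to such a point begins by crossing a piece of level $k$ or $k+1$ from port to port. In the image, either the elevations differ by at least $Br_k$, or the abscissae differ by at least $Br_k/(4N)$.

Now take two distinct points of the set, with feet $y$ and $y'$. A point of the segment is its own foot and has scale $0$. If $r$ is the larger of their scales, then both distances are $\approx|yy'|+r$.
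\end{proof}

\begin{prop}\label{prop:place}
Every placement of a tile $P$ can be extended to placements of its pieces and to positions $f(z)\in\overline{\Omega_P}$ of its marks, so that:
\begin{compactenum}[(a)]
\item the regions of the pieces are disjoint, lie in $\Omega_P$, and contain no position of a mark of $P$;
\item $\|f(z)-f(z')\|\approx|zz'|$ for all marks $z,z'$ of $P$;
\item if $P$ is a link, then the region of each piece lies within distance $\beta D/5$ of its anchor, where $\beta$ is the slope of $\Omega_P$ and $D$ is the distance from the anchor to the nearer tip; moreover the corresponding hair has height at most $\beta D$;
\item if $P$ is a fork or a crown, then each of its ports belongs to exactly one piece, which is a link. The positions of all other marks, and the regions of all other pieces, are at distance $\gtrsim\diam P$ from the complement of $\Omega_P$.
\end{compactenum}
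\end{prop}

\begin{proof}
\emph{Links.} Let $r$ be the scale and $\Lambda$ the length of the spindle, and put $s=\theta\omega r/3$. Split $[p,q]$ into three parts, the first and last of length $s$. Map each part linearly onto one third of the axis. The speed is at least $\Lambda/(3r)\ge W/3\ge V$, and it is $\lesssim1$. Apply Lemma~\ref{lem:comb} in any upright plane with this axis.

A hair has height $h\le r$. Since the ports are clean, its foot is at distance at least $\theta\omega h=3sh/r$ from both of them. Hence $D\ge\Lambda h/(3r)$, and so $\beta D\ge Wh/3\ge30Vh$. This gives (c), and shows that the regions lie in the spindle. The remaining claims come from Lemma~\ref{lem:comb}.

\smallskip\emph{Forks.} Let $L=Br$, and suppose that $m\le N$ windows were selected. Put the entries of the $i$-th row of forks at elevation $iL/(m+1)$, and at abscissae $jL/(4N)$, $j=1,2,\dots$, in planar order. Use the same axes for their regions. These have size $Br'=2L/M$, so they are disjoint.

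For each row of links, apply Lemma~\ref{lem:row} with $Y\ge L/(2N)$, $\Gamma=N$ and $g=L/(4N)$. In the last row, the $j$-th starting point is joined to the point of abscissa $jL/(4N)$ and elevation $L$, whether or not it is a dead end. All spindles have width at least $L/N^4=N^2Mr$, which exceeds $4Wr$. So the links can be placed in them.

Consider a dead end, with a spindle of slope $\beta$ and length $\Lambda$. Place its link in the spindle of slope $\beta$ over the first half of the axis. Its crown needs a cube of side at most $NMr$, by Lemma~\ref{lem:mass}. The diameter of this cube is at most $\beta\Lambda/4$. Put a vertex of the cube at the midpoint of the axis. Choose the orthant whose signs agree with those of the direction of the axis. Then the cube lies in the original spindle, and the hyperplane orthogonal to the axis at the midpoint separates it from the link.

All regions have abscissae in $(-L/3,L/3)$ and lie within distance $g$ of the plane. Only the spindles incident with ports of $P$ approach the elevations $0$ and $L$. This proves (a) and (d). Distinct marks have positions at distance $\approx r$. Their distance in $T$ is also $\approx r$, since the path between them crosses some link or fork from port to port. This proves (b).

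\smallskip\emph{Crowns.} Let $\ell=h(p)$ and $L=\mu(p)^{1/d}$, so that $\ell\le L\le N\ell$. After reflecting and permuting coordinates, the cube is $(0,L)^d$, the port is at $0$, and the first entry $g_1$ of the frame is the largest.

Put $p'$ at $\eta L(1,\dots,1)$. This point is the origin of an upright plane with axes $e=(1,0,\dots,0)$ and $u=(0,1,\dots,1)/\sqrt{d-1}$. Place the first link in the spindle of slope $1/N$ with tips $0$ and $f(p')$. Its width is at least $\eta L/N\ge W\omega\ell$. It lies in the cube and has negative elevation.

Map the spine linearly to the segment of length $L/2$ that starts at $f(p')$ in direction $e$. The speed is at least $2V$. Place the pieces of level at most $k^*$ by Lemma~\ref{lem:comb}. They lie within distance $3w_{k^*}\le0.3\,\eta L$ of this segment.

The inner cube $(4\eta L,(1-\eta)L)^d$ has side $L'=(1-5\eta)L$. By \eqref{eq:mass}, its volume is at least the total mass of the children. Cut from it consecutive slabs orthogonal to $e$, one of volume $\mu(z')$ for each child $T_{z'}$, in the order of the exits of level $k^*$. Put $z'$ at the vertex of its slab with smallest coordinates. The slab has thickness $\varphi L'$, where
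\[
1\ \ge\ \varphi=\mu(z')/L'^{\,d}\ \ge\ \big(h(z')/(N\ell)\big)^d\ \ge\ N^{-38d}.
\]
It is an axis-parallel cube of volume $\mu(z')$ in the frame proportional to $(\varphi g_1,g_2,\dots,g_d)$. This is indeed a frame. All its entries are at most $g_1$, so their largest ratio is at most the larger of $1/\varphi$ and the previous largest ratio. The children are now placed.

The points $f(z')$ lie in the upright plane at elevation $3\eta L\sqrt{d-1}$, and the slabs lie above this elevation. For the top links, apply Lemma~\ref{lem:row} with $Y\ge2\eta L$, $\Gamma=1/\eta$ and $g=N^{-38d}L/2$. The widths are at least $N^{-38d-21}\ell=W\sigma$, as required.

From bottom to top, the first link, the hairs, the top links and the slabs occupy disjoint ranges of elevation. All but the first link stay at distance at least $\eta L/2$ from the boundary of the cube. This proves (a) and (d). The marks not covered by Lemma~\ref{lem:comb} are $p$ and the points $z'$. Each of them is at distance $\approx\ell$ from every other mark, both in $T$ and in the image. This proves (b).
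\end{proof}

\subsection{Bounding the distortion: Proof of Proposition~\ref{prop:main}}

Place the crown $T$ in a cube of volume $\mu(o)$ with the identity frame, and apply Proposition~\ref{prop:place} recursively. This defines $f$ at every point that is a mark of some tile. The definition is consistent, because a point shared by two pieces is a port and keeps its position. Any other point $x$ lies in an infinite decreasing sequence of tiles. By Lemma~\ref{lem:shrink}, the closures of their regions shrink to a point, which we call $f(x)$. Thus $f(P)\subset\overline{\Omega_P}$ for every tile $P$.

\begin{lem}\label{lem:port}
Let $P$ be a tile and $x\in P$. Then $\|f(x)-f(z)\|\lesssim|xz|$ for every port $z$ of $P$, and
\[
\dist\big(f(x),\R^d\setminus\Omega_P\big)\gtrsim\min\{|xz|:z\text{ a port of }P\}.
\]
\end{lem}
\begin{proof}
First let $P$ be a link. Let $y$ be the foot of the hair containing $x$, or $y=x$ if $x$ is on the spine. By Lemma~\ref{lem:comb} \emph{i)} and \eqref{eq:level}, $\|f(x)-f(y)\|\lesssim|xy|$. The speed along the spine is $\lesssim1$, so the first claim follows. By (c), $f(x)$ is at distance at least $\beta D/2$ from the complement of the spindle. On the other hand, $x$ is within distance $\beta D+D/V$ of a port. Since $\beta\ge\omega^2$, the second claim follows.

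Now let $P$ be a fork or a crown, and let $z$ be a port of $P$. Let $P_z$ be the link containing $z$, and let $z^*$ be its other port. For $x\in P_z$, the first claim has just been proved. For $x\notin P_z$ it holds because $|xz|\ge|zz^*|\gtrsim\diam\Omega_P$.

If $x$ belongs to none of the links $P_z$, the second claim follows from (d). Suppose that $x\in P_z$. By (d) and the case of links, there is a threshold $\kappa\approx\diam P$ such that $|xz^*|\le\kappa$ puts $f(x)$ at distance $\gtrsim\diam P$ from the complement of $\Omega_P$. If $|xz^*|>\kappa$, then $\min(|xz|,|xz^*|)\gtrsim|xz|$, and we apply the case of links to $\Omega_{P_z}\subset\Omega_P$.
\end{proof}

This proof uses only the inclusions $f(P)\subset\overline{\Omega_P}$ and two steps of the decomposition. There is no induction on the constants.

Let $x\ne y$ be points of $T$. By Lemma~\ref{lem:shrink}, there is a tile $P$ that contains both, while no piece of $P$ does. If $x$ is a mark of $P$, put $\bar x=x$. Otherwise let $\bar x$ be the nearest port of the piece containing $x$. Define $\bar y$ in the same way.

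The path from $x$ to $y$ leaves these pieces through ports, so $|x\bar x|$ and $|y\bar y|$ are at most $|xy|$. Lemma~\ref{lem:port} and (b) give
\[
\|f(x)-f(y)\|\lesssim|x\bar x|+|\bar x\bar y|+|\bar yy|\le5|xy| .
\]
Conversely, if $x$ is not a mark, then by (a) the point $f(y)$ lies outside the open region of the piece containing $x$. Lemma~\ref{lem:port} then gives $|x\bar x|\lesssim\|f(x)-f(y)\|$. The same holds for $|y\bar y|$. Using (b) and Lemma~\ref{lem:port} once more,
\[
|\bar x\bar y|\lesssim\|f(\bar x)-f(\bar y)\|\lesssim\|f(x)-f(y)\|+|x\bar x|+|y\bar y|\lesssim\|f(x)-f(y)\| .
\]
Hence $|xy|\approx\|f(x)-f(y)\|$. Since $N\le Q^C$, Proposition~\ref{prop:main} is proved.\qed

\section{Proofs of the main theorems}\label{sec:char}

\subsection{The characterization: Proof of Theorem~\ref{thm:char}}

Part \emph{i)} follows from Proposition~\ref{prop:main} and the next lemma, which is proved in the appendix.

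\begin{lem}\label{lem:red}
From a tree metric $X$ one can construct, in polynomial time, a geodesic tree $T$ with $O(n)$ vertices and an embedding $X\to T$ of distortion at most $18$, with the following properties. The tree $T$ satisfies the hypotheses of Proposition~\ref{prop:main} for some $Q\le CQ_d(X)$. The ratio of its diameter to the length of its shortest branch is at most $C\Phi(X)$.
\end{lem}

For part \emph{ii)}, suppose that $|xy|\le\|f(x)-f(y)\|\le c|xy|$ on $X$. Let $k=\lceil10dc^2\rceil+3$. Divide any half-open cube into $k^d$ equal half-open cells, of diameter $a$ say. We claim that some cell contains no point of $f(X)$.

Suppose not. Choose a point of $X$ for every cell of a two-dimensional $k\times k$ layer. Let $x$ and $y$ be the points of two opposite corner cells. The boundary of the layer provides two chains of points from $x$ to $y$, with steps of length at most $2a$ in the tree. Let $z$ be the midpoint of $[x,y]$ in the ambient tree. For each chain, $z$ lies on the path between two consecutive points. So there are points $p$ and $q$, one on each chain, within distance $a$ of $z$.

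Then $\|f(p)-f(q)\|\le2ca$, and the indices of their cells differ by at most $2c\sqrt d+1$ in each coordinate. The two chains come this close only near their ends. Hence $p$ is within distance $(2c\sqrt d+2)a$ of $x$ or of $y$, and $|xy|/2\le5c\sqrt d\,a$. But $|xy|\ge(k-2)a/(c\sqrt d)$. So $k-2\le10dc^2$, a contradiction.

Let $S$ be an $r$-separated subset of a ball of radius $R\ge r$. Then $f(S)$ is $r$-separated and lies in a cube of side $3cR$. Subdivide this cube $j$ times, where $j$ is the least integer with $3c\sqrt d\,Rk^{-j}<r$. By the claim, at most $(k^d-1)^j$ of the final cells are occupied, and each contains at most one point of $f(S)$. Write $k^d-1=k^{d-\varepsilon}$, so that $\varepsilon\ge k^{-d-1}$. Then
\[
\#S\le(k^j)^{d-\varepsilon}\le(3c\sqrt d\,k)^d\,(R/r)^{d-\varepsilon}.
\]
Thus $Q_d(X)\le\max\{(3c\sqrt d\,k)^d,\,k^{d+1}\}\le Cc^{3d}$.\qed

\subsection{The algorithm: Proof of Theorem~\ref{thm:alg}}

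Build $T$ by Lemma~\ref{lem:red}. First suppose that we know a value $Q\le Cn$ for which $T$ satisfies $(\mathrm P_Q)$. Then every quantity that is $\lesssim1$ is polynomial in $n$. Rescale so that all branch lengths, and all distances between points of $X$ in $T$, are at least $1$. The diameter of $T$ is then at most $C\Phi(X)$.

\emph{Clean times.} The selection in Lemma~\ref{lem:clean} can stop once the step for some $\lambda_j\le1$ is done, since all branches have then been treated.

\emph{Masses.} A crown without junctions has a single child, whose height is smaller by a factor at most $1-1/(8V)\leq1-5\eta$. Its mass is therefore $h(p)^d$. A crown that contains a junction has height at least $1$. By Lemma~\ref{lem:mass}, each junction lies in $O(W\log(2\Phi))$ crowns of a given genealogy. So \eqref{eq:mass} computes any mass in polynomial time.

\emph{Positions.} Let $N^{C_1}$ bound the Lipschitz constants of $f$ and $f^{-1}$, and put $\delta=N^{-2C_1}/4$. For each $x\in X$, follow the nested tiles that contain $x$. Stop as soon as $x$ is within distance $\delta$ of a mark of the current tile, and output the position of that mark. By Lemma~\ref{lem:shrink}, this takes $\lesssim\log(2\Phi)$ steps.

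Each step takes polynomial time. A fork has $\lesssim1$ pieces. In a link or a crown, only the levels with $r_k\ge\delta/M$ can contain $x$. There are logarithmically many of these, and each has at most $N$ forks per hair. A placement is determined by the ranks of forks within cells, by the ranks within last rows, and by the masses of children.

The error at each point is at most $N^{-C_1}/4$, while distinct points of $f(X)$ are at least $N^{-C_1}$ apart. So the output has distortion at most $3N^{2C_1}\le Q^C$.

Since $Q$ is not known, run this procedure for $Q=2,4,8,\dots$ up to $Cn$. Abandon a run if it exceeds its time bound or if a required choice is impossible. Compute the distortion of each output and keep the best one. Some run uses a valid $Q\le CQ_d(X)$, and Theorem~\ref{thm:char} \emph{ii)} completes the proof.\qed

\section{Applications}\label{sec:app}

\subsection{The volume bound: Proof of Corollary~\ref{cor:vol}}

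Let $S$ be an $r$-separated subset of a ball of radius $R\ge r$. If $X$ embeds with distortion $c$, comparing volumes gives $\#S\le(2cR/r+1)^d\le(3cR/r)^d$. This is the lower bound.

For the upper bound, let $Q=e\Delta_d(X)+\ln\Phi(X)$. When $\#S\ge2$, we may assume that $r$ is at least the smallest distance in $X$ and that $R\le\diam X$. Then $(R/r)^{1/Q}\le\Phi(X)^{1/Q}\le e$. So $X$ satisfies $(\mathrm P_Q)$, and Theorem~\ref{thm:char} applies.\qed

\medskip
The logarithm cannot be removed. Consider the ultrametric on the leaves of the complete $2^d$-ary tree of height $k$, with distances $2,4,\dots,2^k$. It has bounded volume ratio, but $Q_d\log_2Q_d\ge k-1$.

\subsection{Random trees: Proof of Corollary~\ref{cor:rand}}

In this section, constants may depend on the offspring law, and $n$ ranges over the possible sizes. We show that $\Delta_2(\mathcal T_n)=O(\log n)$ with high probability. Since $\Delta_d\le\Delta_2$ and $\Phi(\mathcal T_n)\le n$, the upper bound then follows from Corollary~\ref{cor:vol}.

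We use two classical facts about the unconditioned tree \cite{AN,Jan}. It has exactly $n$ vertices with probability of order $n^{-3/2}$. For $u\ge1$, the probability $q_u$ that its height is at least $u-1$ is $O(1/u)$.

Let $Y_{m,u}$ be the number of vertices of generation $m$ whose subtree has height at least $u-1$. The offspring generating function satisfies $F(1+x)\le1+x+O(x^2)$ for small $x\geq0$. So its $m$-th iterate satisfies $F_m(1+x)\le1+2x$ for $0\le x\le c_0/(m+1)$, where $c_0>0$ is a small constant. Take $y=c_1u/(u+m)$ with $c_1>0$ small. Then
\[
\mathbf E\big[(1+y)^{Y_{m,u}}\big]=F_m(1+q_uy)\le2 .
\]
By Markov's inequality, there is a constant $K$ such that
\begin{equation}\label{eq:gw}
Y_{m,u}\le K(1+m/u)\log n
\end{equation}
fails with probability at most $n^{-10}$. Given that it exists, the $i$-th vertex in depth-first order is the root of a copy of the unconditioned tree. Take a union bound over $i,m,u\le n$, and divide by the probability of having $n$ vertices. With high probability, \eqref{eq:gw} then holds in the subtree of every vertex of $\mathcal T_n$, for all $m$ and $u$.

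Let $S$ be an $r$-separated subset of a ball of radius $R$. We may assume that $1\le r\le R\le n$. The ball is contained in generations $0$ to $2R$ of the subtree of some vertex, and we measure depths in that subtree. Put $u=\lceil r/4\rceil$, so that $2u-2<r/2$. At most one point of $S$ has depth less than $u-1$. Send each other point to its nearest ancestor that is at distance at least $u-1$ from it and has depth divisible by $u$. This moves points by at most $2u-2$, so the map is injective on $S$. Therefore
\[
\#S\le1+\sum_{0\le j\le2R/u}Y_{ju,u}=O\big((R/r)^2\log n\big),
\]
as claimed.

Finally, the maximum degree of the uniform labelled tree is $(1+o(1))\log n/\log\log n$ in probability \cite{Moon}. The volume ratio $\Delta_d$ is at least the maximum degree, so Corollary~\ref{cor:vol} gives the lower bound.\qed

\appendix
\section{From tree metrics to geodesic trees: Proof of Lemma~\ref{lem:red}}

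Gupta \cite{Gu01} proved that any subset of a weighted tree is, up to distortion $8$, the full vertex set of a weighted tree, and that this tree can be found in polynomial time. This changes $Q_d$ and $\Phi$ by constant factors. So we assume that $X$ is the vertex set of a rooted weighted tree. Put $Q=Q_d(X)$ and $s=d-1/Q\ge3/2$.

We cannot simply fill in the edges, because many long edges of different scales may leave a small ball. Following Gupta and Talwar \cite{GT}, we reattach the edges to auxiliary paths. Their result controls the doubling dimension up to a constant factor, whereas we must preserve the exponent $s$, so we give the argument in full.

\head{Construction} Choose maximal $2^j$-separated sets $X_j\subset X$, for $j\in\mathbb Z$, with $X_{j+1}\subset X_j$. Let $v$ be a vertex with parent $u$, and put $\ell_v=|uv|$. Let $j(v)$ be the integer with $\ell_v/16<2^{j(v)}\le\ell_v/8$. Choose $w(v)\in X_{j(v)}$ at distance less than $2^{j(v)}$ from $u$. At each $w$ that is chosen at least once, attach a new segment, its \emph{antenna}, of length $\max\{2^{j(v)}:w(v)=w\}$. Detach the edge of $v$ from $u$, and attach it to the antenna of $w(v)$ at distance $2^{j(v)}$ from $w(v)$. Call the result $T$.

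The original path from $u$ to $w(v)$ uses only edges shorter than $\ell_v$. By induction on $\ell_v$, the vertices $u$ and $v$ are joined in $T$ by a path of length at most $\ell_v+\ell_v/8+2\ell_v/8\le2\ell_v$. So $T$ is connected. Contracting the antennas leaves $n$ vertices and $n-1$ edges, so $T$ is a tree. Conversely, the edge of $v$ has length $\ell_v$ and $|v\,w(v)|\le9\ell_v/8$. Hence distances between points of $X$ in $T$ are between $8/9$ and $2$ times the original ones. The total distortion is at most $8\cdot9/4=18$.

\head{Packing} Call the edges and the antennas \emph{bars}. The \emph{label} of a bar is its endpoint in $X$, namely $v$ for the edge of $v$ and $w$ for the antenna of $w$. The labels of the edges of length at least $2^i$ are $2^i$-separated in the original metric. So are the labels of the antennas of length at least $2^i$, since they belong to $X_i$.

Let $S$ be an $r$-separated subset of a ball of $T$ of radius $R\ge r$. The points of $S$ within distance $r/4$ of $X$ number at most $CQ(R/r)^s$, by the packing condition for $X$. Every other point lies on a bar of length more than $r/4$.

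For $r/8<2^i\le100R$, at most $CQ(R/2^i)^s$ bars with length in $[2^i,2^{i+1})$ meet the ball. Each contains at most $10\cdot2^i/r$ points of $S$. Since $s\ge3/2$, the sum over $i$ is at most $CQ(R/r)^s$.

The remaining bars have length more than $100R$, and we call them \emph{long}. Each contains at most $3R/r$ points of $S$. It suffices to show that at most $CQ$ of them meet the ball. Note that a long edge is attached to its antenna at distance more than $6R$ from $X$.
\begin{itemize}
\item Suppose that the ball meets $X$, so that all its points are within distance $2R$ of $X$. A point of an antenna is at least as close to the label of that antenna as to any other point of $X$. A point of a long edge that is within distance $2R$ of $X$ is within distance $2R$ of the label of that edge. So the labels of the long bars that meet the ball are within distance $3R$ of its centre. By separation, there is at most one long antenna and one long edge.
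\item Suppose that the ball avoids $X$. Then it lies in the union of one antenna and the edges attached to it. If it meets two or more long edges, it contains their points of attachment. The distances of these points from the label $w$ of the antenna are powers of two, which exceed $6R$ and differ by at most $2R$. So they all equal the same $2^j$. The labels of these edges are $8\cdot2^j$-separated and within distance $18\cdot2^j$ of $w$ in the original metric. There are at most $3^dQ$ of them.
\end{itemize}

Finally, attach a segment of length $\diam T$ at the original root, and take its free end as the new root $o$. This adds at most $3R/r$ to the counts above, so the tree satisfies $(\mathrm P_{CQ})$. The root is at distance at least $h(o)/2$ from every junction. Every branch ends with a full original edge, which gives the bound on the branch lengths.\qed

\end{document}
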